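\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}

\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\bF}{\mathbf{F}}
\newcommand{\bff}{\mathbf{f}}
\newcommand{\bg}{\mathbf{g}}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\bL}{\mathbf{L}}
\newcommand{\bT}{\mathbf{T}}
\newcommand{\J}{\mathcal{J}}
\newcommand{\sM}{\mathsf{M}}
\newcommand{\dx}{\mathrm{d}}
\DeclareMathOperator{\rk}{rk}
\allowdisplaybreaks

\newtheorem{Theorem}{Theorem}
\newtheorem{Lemma}{Lemma}

\begin{document}

\title{On Diophantine inequalities with forms of mixed degrees}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $F_1,\dots,F_R$ be real forms of arbitrary degrees, with a non-singular
real common zero and with Birch rank large in terms of $R$ and of the degrees.
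We prove that their values at integer points are dense in $\R^R$ if and only if
the algebra $\R[F_1,\dots,F_R]$ contains no non-constant polynomial with
rational coefficients. In that case the values also satisfy the expected
asymptotic formula.
\end{abstract}

\maketitle

\section{Introduction}

This paper establishes an analogue of the Oppenheim conjecture for systems of
real forms in many variables whose degrees need not be equal.
Let $\bF=(F_1,\dots,F_R)$ be real forms in $x=(x_1,\dots,x_n)$, of degrees
$d_i\ge1$. Put $D=d_1+\dots+d_R$ and
$X\circ\zeta=(X^{d_1}\zeta_1,\dots,X^{d_R}\zeta_R)$.
The rank of a form $F$ is the codimension of
$\{z\in\C^n\colon\nabla F(z)=0\}$; it is infinite for a non-zero linear form.
We write $\rk\bF$ for the least rank of a non-trivial real linear combination
of forms $F_i$ of the same degree.
For $w\in C_c^\infty(\R^n)$, let $\sigma_w=\sigma_w^{\bF}$ be the density of
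the image of $w(u)\,\dx u$ under $\bF$. It is bounded and continuous when the
rank is large. We prove the following.

\begin{Theorem}\label{Th:main}
For all $d$ and $R$ there is a number $r_0(d,R)$ with the following property.
Suppose that all $d_i\le d$, that $\rk\bF\ge r_0(d,R)$, and that
\begin{equation}\label{alg}
 \R[F_1,\dots,F_R]\cap\Q[x_1,\dots,x_n]=\Q .
\end{equation}
Then, for $w\in C_c^\infty(\R^n)$ and $\phi\in C_c^\infty(\R^R)$, we have
\begin{equation}\label{asymp}
 \sum_{x\in\Z^n}w(x/X)\,\phi\bigl(\bF(x)-X\circ\zeta\bigr)
 =\Bigl(\sigma_w(\zeta)\int\phi+o(1)\Bigr)X^{n-D}
\end{equation}
as $X\to\infty$, uniformly in $\zeta\in\R^R$.
Moreover, for a system of rank at least $r_0(d,R)$ with a non-singular real
zero, $\bF(\Z^n)$ is dense in $\R^R$ if and only if \eqref{alg} holds.
\end{Theorem}

A system defining a smooth complete intersection has rank at least $n-R$, so
the theorem covers all such systems in sufficiently many variables. Nothing is
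assumed about rational approximations to the coefficients. When the degrees
differ, it is not enough to ask for irrationality in each degree separately:
if $Q$ is a real quadratic form and $G$ an integral quartic form, the values of
the pair $(Q,G+\theta Q^2)$ are never dense.

For one quadratic form the density of values is the theorem of Margulis
\cite{Margulis}. Dani and Margulis \cite{DM} and Gorodnik \cite{Gorodnik}
treated a quadratic form $Q$ together with a linear form $L$, assuming that no
non-trivial combination of $Q$ and $L^2$ is rational; condition \eqref{alg}
extends theirs. Our framework is the method of Davenport and Heilbronn
\cite{DH}, as refined by Bentkus and G\"otze \cite{BG} and Freeman
\cite{Freeman}. It has been applied by M\"uller \cite{Muller} to systems of
quadratic forms, by Parsell \cite{Parsell} to diagonal systems of unequal
degrees, and by Chow \cite{Chow} to linear forms on a rational cubic
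hypersurface. Schmidt \cite{SchmidtOdd} proved that systems of odd degrees take
small values. For \emph{integral} forms of unequal degrees there are the
asymptotic formulae of Schmidt \cite{Schmidt} and of Browning and Heath-Brown
\cite{BHB}, which extend that of Birch \cite{Birch}. We know of no earlier
density criterion for general real systems containing two distinct degrees
greater than $1$.

We take the Fourier transform only in the forms of top degree, and keep the
other inequalities as constraints on the summation. The main tools are
therefore estimates for exponential sums over the integer points near a real
variety, namely Theorems \ref{Th:sums} and \ref{Th:inverse} of
\S\ref{sec:sums}. The first says that such a sum cannot be large at two
moderately close frequencies. Without constraints, this repulsion principle is
due to Bentkus and G\"otze \cite{BG} and M\"uller \cite{Muller}; Rydin Myerson
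\cite{RM} developed it for systems of one degree and announced applications to
real forms. The second identifies the frequencies at which the sum stays large,
and it is there that \eqref{alg} enters.

\section{Proof of Theorem \ref{Th:main}}

We write $e(z)=e^{2\pi iz}$. For a form $F$ of degree $k$, let
$\widetilde F(h_1,\dots,h_k)=\partial_{h_1}\cdots\partial_{h_k}F$ be its
symmetric multilinear form. For $M\ge1$, a function is \emph{$M$-smooth} if it
is supported in a fixed ball and its derivatives of order $j$ are $O_j(M^j)$
for all $j\ge0$. An \emph{exponent} is a number depending only on $d$, $R$ and
the numbers $A$, $K$ occurring in the statement at hand. Throughout, the rank
is assumed to exceed a sufficiently large exponent, and $K'$ denotes an
exponent that may be taken as large as we wish. Implied constants may depend
also on the forms, on $n$, and on the constants in the definition of
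smoothness. They never depend on $\zeta$.

We first deduce the last assertion of the theorem from \eqref{asymp}. If
\eqref{alg} fails, there is a non-constant real polynomial $\Psi$ with
$\Psi(\bF)\in\Z[x]$. Then $\bF(\Z^n)$ lies in the closed nowhere dense set
$\Psi^{-1}(\Z)$. Conversely, if $w\ge0$ is positive at a non-singular real
zero, then $\sigma_w(0)>0$ by the implicit function theorem, and \eqref{asymp}
with $\zeta=0$ gives density.

We shall prove \eqref{asymp} under the following hypothesis.
\begin{itemize}
\item[(I)] There is no $k$ such that a non-trivial real linear combination of
the forms of degree $k$, plus a real polynomial in the forms of degree less
than $k$, lies in $\Q[x]$.
\end{itemize}
It follows from \eqref{alg}. Indeed, by \eqref{alg} such an expression is
constant. Taking its part of degree $k$, we see that the linear combination is
a sum of products of at least two forms of lower degree. Its gradient vanishes
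at their common zeros, so its rank is at most $R$, which is excluded.

For $X,T\ge1$ let
\begin{equation}\label{N-def}
 N(X,T)=X^{-n}(X/T)^D\sum_{x\in\Z^n}w(x/X)\,
 \phi\bigl(\bF(x/T)-(X/T)\circ\zeta\bigr).
\end{equation}
We have to show that $N(X,1)=\sigma_w(\zeta)\int\phi+o(1)$. We use induction on
the largest degree $d$, for all $R$ and $n$ at once. For the empty system
\eqref{N-def} is a Riemann sum.

Write $\bF=(\bff,\bg)$ and $\zeta=(\zeta_0,\zeta')$. Here $\bff$ consists of
the $t$ forms of degree $d$, and $\bg=(g_1,\dots,g_s)$ has degrees $k_j<d$
with sum $D'$. Let $\widehat\phi(\alpha,\cdot)$ be the Fourier transform of
$\phi$ in the first $t$ variables, and put $w_\gamma=w\,e(\gamma\cdot\bff)$.
Fourier inversion gives
\begin{equation}\label{inversion}
 N(X,T)=X^{dt}\int_{\R^t}N'(\alpha)\,e(-X^d\alpha\cdot\zeta_0)\,\dx\alpha ,
\end{equation}
where $N'(\alpha)$ is \eqref{N-def} formed with $\bg$, $w_{X^d\alpha}$,
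$\widehat\phi(T^d\alpha,\cdot)$ and $\zeta'$. When $T=1$ we have
$N'(\alpha)=(1+|\alpha|)^{-t-1}S(\alpha)$, with
\begin{equation}\label{S-def}
 S(\alpha)=X^{D'-n}\sum_{x\in\Z^n}w(x/X)\,
 \psi_\alpha\bigl(\bg(x)-\tau\bigr)\,e\bigl(\alpha\cdot\bff(x)\bigr).
\end{equation}
Here $\tau\in\R^s$, and the functions $\psi_\alpha$ are $1$-smooth uniformly
in $\alpha$ and continuous in $\alpha$.

Fix a large $P$ and split $\R^t$ into the major, intermediate and trivial arcs
\[
 \mathfrak M=\{|\alpha|\le PX^{-d}\},\qquad
 \mathfrak m=\{PX^{-d}<|\alpha|\le P\},\qquad
 \mathfrak t=\{|\alpha|>P\}.
\]
Let $I(\mathfrak M)$, $I(\mathfrak m)$, $I(\mathfrak t)$ be their contributions
to \eqref{inversion} with $T=1$. We let $X\to\infty$ first, and then
$P\to\infty$.

\subsection{The major arc}

On $\mathfrak M$ we may replace $\widehat\phi(\alpha,\cdot)$ by
$\widehat\phi(0,\cdot)$. This changes $N'(\alpha)$ by $O(|\alpha|)$, by the
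upper bound \eqref{upper} below. For each fixed $\gamma=X^d\alpha$ the
induction hypothesis applies to $\bg$ and $w_\gamma$. By bounded convergence
and Lemma \ref{L:osc},
\begin{equation}\label{major}
\begin{split}
 I(\mathfrak M)&=\Bigl(\int\phi\Bigr)\int_{|\gamma|\le P}
 \sigma^{\bg}_{w_\gamma}(\zeta')\,e(-\gamma\cdot\zeta_0)\,\dx\gamma+o(1)\\
 &=\sigma_w(\zeta)\int\phi+O(P^{-1})+o(1).
\end{split}
\end{equation}

\subsection{The intermediate arc}

This is where irrationality is used. The quantities $Z$ and $Z_\infty$ in the
next proof are defined in \S\ref{sec:sums}.

\begin{Lemma}\label{L:decay}
As $X\to\infty$ we have $S(\alpha)\to0$, uniformly in $\tau$ and uniformly for
$\alpha$ in compact subsets of $\R^t\setminus\{0\}$.
\end{Lemma}

\begin{proof}
If $d=1$, then by (I) the coefficient vector of $\alpha\cdot\bff$ stays away
from $\Z^n$, and Poisson summation suffices. Let $d\ge2$, and consider a
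sequence $X\to\infty$ along which $\alpha\to\alpha_0\ne0$. Fix
$\Lambda\ge T\ge2$. By Theorem \ref{Th:sums}(a) with $\alpha'=\alpha$, and the
continuity of $Z$ in its first argument,
\[
 \limsup|S(\alpha)|^{2^{d+1}}
 \ll T^{-1}+T^CZ(2\alpha_0\cdot\widetilde\bff;\Lambda,T).
\]
We claim that $Z_\infty(2\alpha_0\cdot\widetilde\bff;T)=0$. Otherwise we apply
Theorem \ref{Th:inverse} and set all the vector variables equal to $x$. This
shows that $2\,d!\,\alpha_0\cdot\bff$ differs from a rational polynomial by a
polynomial in $\bg$, contrary to (I). Now let $\Lambda\to\infty$ and then
$T\to\infty$.
\end{proof}

Put $T=P^{1/(4d)}$. Theorem \ref{Th:sums}(b), with $A=1$ and $\alpha'=\alpha$,
gives $S(\alpha)\ll T^{-1}$ for $PX^{-d}<|\alpha|\le1/(2T)$. By Lemma
\ref{L:decay}, the same bound holds on the rest of $\mathfrak m$ once $X$ is
large. Theorem \ref{Th:sums}(c), with $T=1$ there, shows that the integral of
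$X^{dt}|S|^{1/2}$ over any unit cube is $O(1)$. Summing over unit cubes with
the weight $(1+|\alpha|)^{-t-1}$, we obtain
\begin{equation}\label{minor}
 I(\mathfrak m)\ll P^{-1/(8d)}
\end{equation}
for all large $X$.

\subsection{The trivial arc}

Since $S\ll1$, the same bound over unit cubes gives
$I(\mathfrak t)\ll P^{-1}$. Together with \eqref{major} and \eqref{minor},
this proves Theorem \ref{Th:main}.

\subsection{Remark on the choice of the parameters}

Theorems \ref{Th:wide} and \ref{Th:sums} below are proved together, by a
separate induction on $d$ which does not use Theorem \ref{Th:main}.
Theorem \ref{Th:inverse} in degree $d$ uses \eqref{asymp} only for systems of
degree less than $d$ satisfying (I). Every auxiliary system has a number of
forms bounded in terms of $d$ and $R$, and has rank at least $\rk\bF$. Hence
$r_0$ depends only on $d$ and $R$. The value produced by the argument is very
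large, and we have not tried to compute it.

\section{Exponential sums near a real variety}\label{sec:sums}

No irrationality is needed if the values of the forms are observed at a
coarser scale.

\begin{Theorem}\label{Th:wide}
Let $K\ge1$. There is an exponent $b$ such that, if $T\ge1$, $X\ge T^b$, $w$ is
$T^K$-smooth and $\phi$ is $1$-smooth, then
\[
 N(X,T)=\sigma_w(\zeta)\int\phi+O(T^{-K}).
\]
\end{Theorem}

The case $T=1$ gives, uniformly in $\varpi\in\R^R$,
\begin{equation}\label{upper}
 \#\{x\in\Z^n\colon|x|\le X,\ |\bF(x)-\varpi|\le1\}\ll X^{n-D}.
\end{equation}

To state the other two results we need a multilinear model of \eqref{S-def}.
Let $\J$ be the set of pairs $(j,I)$ with $1\le j\le s$,
$I\subseteq\{1,\dots,d\}$ and $|I|=k_j$. Let $\J_i$ consist of the pairs with
$i\in I$. Its cardinality $a$ does not depend on $i$. For $h=(h_1,\dots,h_d)$
put
\[
 \xi(h)=\bigl(\widetilde g_j(h_I)\bigr)_{(j,I)\in\J},\qquad
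 \xi^{(i)}(h)=\bigl(\widetilde g_j(h_I)\bigr)_{(j,I)\in\J_i}.
\]
The degrees of the components of $\xi$ add up to $da$. For a real $d$-linear
form $\Gamma$ and $\bL,\bT\in(0,\infty)^d$, write $y_i=h_i/T_i$ and define
\begin{equation}\label{Z-def}
 Z(\Gamma;\bL,\bT)=\prod_{i=1}^d\frac{L_i^{a-n}}{T_i^{n}}
 \sum_{h\in(\Z^n)^d}
 \exp\Bigl(-\pi\sum_i\frac{|y_i|^2}{L_i^2}-\pi|\xi(y)|^2\Bigr)e(\Gamma(h)).
\end{equation}
A scalar in place of $\bL$ or $\bT$ denotes a constant vector. Lemma
\ref{L:shrink} shows that $Z\ge0$ and that
$Z_\infty(\Gamma;\bT)=\lim_{L\to\infty}Z(\Gamma;L,\bT)$ exists.

\begin{Theorem}\label{Th:sums}
Let $A,K,T,X\ge1$, and let $S$ be any sum of the shape \eqref{S-def} in which
$w$ is $T^A$-smooth. Then $S\ll1$. Moreover, with $\beta=\alpha\pm\alpha'$, the
following hold.

{\rm(a)} If $d\ge2$, there are exponents $b$, $C$ such that, for $X\ge T^b$
and $T\le\Lambda\le X^{1/2}$,
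\[
 |S(\alpha)S(\alpha')|^{2^d}\ll
 T^{-K}+T^CZ(\beta\cdot\widetilde\bff;\Lambda,T).
\]

{\rm(b)} If $(T^{4A}/X)^d\le|\beta|\le1/T$, then
$S(\alpha)S(\alpha')\ll T^{-K}$.

{\rm(c)} For every unit cube $\mathfrak U\subset\R^t$ we have
$X^{dt}\int_{\mathfrak U}|S(\alpha)|^{1/2}\,\dx\alpha\ll T^{5Adt}$.
\end{Theorem}

\begin{Theorem}\label{Th:inverse}
Let $d\ge2$, let $\bg$ satisfy {\rm(I)}, and let $\Gamma$ be a real $d$-linear
form. If $Z_\infty(\Gamma;\bT)>0$ for some $\bT$, then there is a real
polynomial $\Psi$ such that $\Gamma(h)-\Psi(\xi(h))$ has rational coefficients.
\end{Theorem}

Theorem \ref{Th:inverse} is close in spirit to work of Kazhdan and Ziegler
\cite{KZ} and of Lampert and Ziegler \cite{LZ} on varieties of high rank over
finite fields, although we do not use their results.

For a form $F$ write
$F(z_1u_1+\dots+z_mu_m)=\sum_{\mathbf a}z^{\mathbf a}F_{\mathbf a}(u_1,\dots,u_m)$.
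A system is \emph{derived} from $\bF$ if its members are linearly independent
forms lying in the real span of the $(F_i)_{\mathbf a}$. By Lemma
\ref{L:derived}, such a system has rank at least $\rk\bF$. In particular this
applies to $\xi$.

We also need two properties of $Z$, which are proved in \S\ref{sec:Z}. The
first is a relative form of Davenport's shrinking lemma
\cite[Chapter 12]{Davenport}. The second uses the positivity familiar from the
analytic rank of tensors \cite{Lovett}.

\begin{Lemma}\label{L:shrink}
We have $Z\ge0$. If $K\ge1$, $L\ge\Lambda\ge2$ and all $T_i\ge\Lambda^{-1/2}$,
then, uniformly in $\Gamma$ and $\bT$,
\[
 Z(\Gamma;L,\bT)\le\bigl(1+O(\Lambda^{-1})\bigr)Z(\Gamma;\Lambda,\bT)
 +O(\Lambda^{-K}).
\]
The limit $Z_\infty(\Gamma;\bT)$ exists, and it is unchanged if one of the $d$
parameters $L$ is replaced by $2L$.
\end{Lemma}

\begin{Lemma}\label{L:centre}
In \eqref{Z-def}, replace each $|y_i|^2$ by $|y_i-z_i|^2$ with $z_i\in\R^n$,
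and add to $\Gamma$ any real multilinear forms in proper subsets of the
vectors $h_i$. The resulting expression has modulus at most
$Z(\Gamma;\bL,\bT)$.
\end{Lemma}

\subsection{Proof of Theorem \ref{Th:wide}}

For the empty system the error is $O(T^K/X)$. Assume the theorem in degrees
less than $d$. The next subsection deduces from this Theorem \ref{Th:sums} in
degree $d$, so we may use that result here.

We start from \eqref{inversion} and put $P=T^{4Kd}$. If $|\gamma|\le P$, then
$w_\gamma$ is $P$-smooth, and the induction hypothesis gives
\[
 N'(\gamma X^{-d})=\sigma^{\bg}_{w_\gamma}(\zeta')\int\phi
 +O\bigl(T^{-K'}+P(T/X)^d\bigr).
\]
By Lemma \ref{L:osc}, the range $|\alpha|\le PX^{-d}$ therefore contributes
$\sigma_w(\zeta)\int\phi+O(T^{-K})$, if $b$ is large.

For the other $\alpha$, apply a smooth partition of unity at scale $1$ to the
values of $\bg$. For any fixed $J$, this writes
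$T^{D'}(1+T^d|\alpha|)^JN'(\alpha)$ as a sum of $O(T^{D'})$ terms of the shape
\eqref{S-def}. We apply Theorem \ref{Th:sums} to each, with $T^{1/2}$ in place
of $T$ and $A=2K$. By (c), the integral of $X^{dt}|S|^{1/2}$ over a unit cube
is $O(T^{5Kdt})$. If $PX^{-d}<|\alpha|\le\frac12T^{-1/2}$, then
$S(\alpha)\ll T^{-K'}$ by (b). For larger $|\alpha|$ we use $S\ll1$ and
\[
 (1+T^d|\alpha|)^{-J}\ll T^{-J/4}(1+|\alpha|)^{-J/2}.
\]
Both ranges contribute $O(T^{-K})$ when $K'$ and $J$ are large. \qed

\subsection{Proof of Theorem \ref{Th:sums}}

We use Theorem \ref{Th:wide} and \eqref{upper} only in degrees less than $d$.
The bound $S\ll1$ follows from \eqref{upper}, so in (a) and (b) we may assume
$T\ge2$. Conjugating the second factor if necessary, we have to bound a product
$S_1S_2$ of sums with weights $w_1,w_2$ and frequencies satisfying
$\alpha_1+\alpha_2=\beta$. Put $\Gamma=\beta\cdot\widetilde\bff$ and $L=X/T$.

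\smallskip
\noindent\textbf{Differencing.}
Let $\chi\ge0$ be a fixed $1$-smooth function equal to $1$ on a large ball, and
put $\nu(x)=\chi(T^{-1}\circ(\bg(x)-\tau))$. The factor $\nu(x)$ may be
inserted in \eqref{S-def}. Expressing $\psi_\alpha$ through its Fourier
transform, we find $\gamma_1,\gamma_2\in\R^s$ such that
\[
 S_1S_2\ll X^{2D'-2n}\Bigl|\sum_{h_0}\sum_xu_1(x)u_2(x+h_0)\Bigr|,
 \qquad
 u_l=w_l(\cdot/X)\,\nu\,e(\alpha_l\cdot\bff+\gamma_l\cdot\bg).
\]
For $0\le p\le d$, take the $p$-fold multiplicative difference of the function
$x\mapsto u_1(x)u_2(x+h_0)$ with steps $h_1,\dots,h_p$. Let $U_p$ be its sum
over $x,h_0,\dots,h_p$. Put
\[
 E_p=\sum_jk_j\binom p{k_j},\qquad
 D_p=\sum_jk_j\sum_{i\le k_j}\binom pi,\qquad
 V_p=X^{n(p+2)-D_{p+1}}.
\]
In a non-zero term of $U_p$, the function $\nu$ is non-zero at all vertices of
a cube with edges $h_0,\dots,h_p$. Hence $h_i\ll X$, and
$\widetilde g_j(h_I)\ll T^{k_j}$ whenever $I\subseteq\{0,\dots,p\}$ and
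$|I|=k_j$. By \eqref{upper} there are $O(T^{E_{p+1}}X^{n(p+1)-E_{p+1}})$ such
tuples $(h_0,\dots,h_p)$. Since $2D_{p+1}=D_{p+2}+E_{p+1}$, Cauchy's inequality
gives
\[
 |U_p/V_p|^2\ll T^{E_{p+1}}\,U_{p+1}/V_{p+1}.
\]
Note that $V_0=X^{2n-2D'}$.

In $U_d$ the phase is $\Gamma(h)$, where $h=(h_1,\dots,h_d)$. Write
$\mathbf x=(x^{(1)},x^{(2)})=(x,x+h_0)$. Let $\bH(\mathbf x,h)$ be the system
of iterated additive differences
\[
 \Delta_{h_I}g_j(x^{(l)}),\qquad
 l=1,2,\quad I\subseteq\{1,\dots,d\},\quad|I|<k_j .
\]
The system $(\widetilde\bff,\bH,\xi)$ is derived from $\bF$. To see linear
independence, note that $\Delta_{h_I}g_j(x^{(l)})$ contains the polarization of
$g_j$ which is linear in each $h_i$, $i\in I$, and has degree $k_j-|I|$ in
$x^{(l)}$. This multidegree occurs for no other pair $(l,I)$. The same argument
applies with more base points $x^{(l)}$.

The values of $\bg$ at the vertices of the cube are an injective linear
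function of $(\bH,\xi)$. We conclude that, for some exponent $C_0$,
\begin{equation}\label{differenced}
 |S_1S_2|^{2^d}\ll T^{C_0}\bigl|\langle\Omega\,e(\Gamma)\rangle\bigr|,
 \qquad\text{where}\quad
 \langle f\rangle=L^{da}X^{-nd}\sum_hf(h)
\end{equation}
and
\[
 \Omega(h)=L^{D_{d+1}-da}X^{-2n}\sum_{\mathbf x}
 W\Bigl(\frac{\mathbf x}X,\frac hX\Bigr)\,
 \Phi\Bigl(\bH\Bigl(\frac{\mathbf x}T,\frac hT\Bigr)-L\circ\zeta^*,\
 \xi\Bigl(\frac hT\Bigr)\Bigr).
\]
Here $W$ is $T^A$-smooth, $\Phi\ge0$ is a fixed $1$-smooth function, and
$\zeta^*$ is determined by $\tau$ and $X$. The degrees in $\bH$ add up to
$D_{d+1}-da$.

\smallskip
\noindent\textbf{Smoothing of $\Omega$.}
Assume that $X\ge T^b$ with $b$ large. Let $R_1$ be the number of forms in
$\bH$, and let $M\ge T^A$ be a power of $T$ to be chosen. Fix a $1$-smooth
$\kappa\ge0$ on $\R^{R_1}$ with integral $1$, and put
$\kappa_M(z)=M^{R_1}\kappa(Mz)$. Define
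\[
 W_*(v)=\int W(u,v)\,\kappa_M\bigl(\bH(u,v)-\zeta^*\bigr)\,\dx u,\qquad
 \Phi_*(\cdot)=\int\Phi(z,\cdot)\,\dx z,
\]
and $\Omega_*(h)=W_*(h/X)\,\Phi_*(\xi(h/T))$. The function $M^{-R_1}W_*$ is
$M$-smooth.

Let $\Sigma$ be the density of the image of
$W(u,v)\overline{W(u',v)}\,\dx u\,\dx u'\,\dx v$ under the derived system
$(\bH(u,v),\bH(u',v),\xi(v))$. We apply Theorem \ref{Th:wide} to this system,
to $(\bH,\xi)$, and to $\xi$. With $c=\int\Phi_*^2$, and up to errors
$O(M^{2R_1}T^{-K'})$, it gives
\begin{align*}
 \langle|\Omega|^2\rangle&=c\,\Sigma(\zeta^*,\zeta^*,0),\\
 \langle\Omega\overline{\Omega_*}\rangle
 &=c\int\Sigma(\zeta^*,\zeta^*+z',0)\,\kappa_M(z')\,\dx z',\\
 \langle|\Omega_*|^2\rangle
 &=c\iint\Sigma(\zeta^*+z,\zeta^*+z',0)\,\kappa_M(z)\kappa_M(z')\,\dx z\,\dx z'.
\end{align*}
By Lemma \ref{L:osc}, $\Sigma$ has Lipschitz constant $O(T^{C_1})$, where the
exponent $C_1\ge A$ does not depend on $M$. Choose $M=T^{C_1+2K+2C_0}$, and
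then choose $K'$ large. We get
$\langle|\Omega-\Omega_*|^2\rangle\ll T^{-2K-2C_0}$.
Both functions are supported where $h\ll X$ and $\xi(h/T)\ll1$. By
\eqref{upper}, this set has mass $O(1)$ for $\langle\cdot\rangle$. Hence
\begin{equation}\label{smoothed}
 |S_1S_2|^{2^d}\ll T^{-K}+T^{C_0}\bigl|\langle\Omega_*\,e(\Gamma)\rangle\bigr|.
\end{equation}

\smallskip
\noindent\textbf{Proof of (a).}
By a partition of unity, $W_*$ is a sum of $O(M^{nd})$ functions
$M^{R_1}f(M(v-z))$, each with a $1$-smooth $f$. Every $1$-smooth function can
be written as $e^{-\pi|u|^2}\int c(\lambda)e(\lambda\cdot u)\,\dx\lambda$ with
$\int|c|\ll1$. We do this for each $f$ and for $\Phi_*$. As $d\ge2$, all the
new phases are of the kind allowed in Lemma \ref{L:centre}. Comparing
normalizations, we obtain
\[
 \langle\Omega_*\,e(\Gamma)\rangle\ll M^{R_1+da}\,Z(\Gamma;L/M,T).
\]
For large $b$ we have $L/M\ge X^{1/2}\ge\Lambda\ge T$. Lemma \ref{L:shrink}
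then gives $Z(\Gamma;L/M,T)\ll Z(\Gamma;\Lambda,T)+T^{-K'}$, and (a) follows
from \eqref{smoothed}.

\smallskip
\noindent\textbf{Proof of (b).}
Increasing $T$ keeps $w$ $T^A$-smooth and strengthens the conclusion. So we may
assume that $|\beta|=(T^{4A}/X)^d$ or $|\beta|=1/T$. Let $b$ be a large
exponent.

Suppose first that $s=0$ or $X<T^b$. We expand $\psi_\alpha$ as before, without
inserting $\nu$, and fix $h_0$. The phase in $x$ is $\beta\cdot\bff$ plus terms
of lower degree. Lemma \ref{L:Weyl} gives $S_1S_2\ll X^{2D'}T^{-K'}$, which
suffices. From now on $s\ge1$, so that $d\ge2$, and $X\ge T^b$.

If $|\beta|X^d=T^{4Ad}$, the weight $W(u,v)e(X^d\Gamma(v))$ is
$T^{4Ad}$-smooth. We apply Theorem \ref{Th:wide} to $(\bH,\xi)$ with this
weight, and express the density by Fourier inversion. This gives
\[
 \langle\Omega\,e(\Gamma)\rangle\ll T^{-K'}+
 \int\Bigl|\iint W\,e\bigl(X^d\beta\cdot\widetilde\bff
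 +\gamma\cdot(\bH,\xi)\bigr)\,\dx u\,\dx v\Bigr|\,\dx\gamma .
\]
By Lemma \ref{L:osc} for $(\widetilde\bff,\bH,\xi)$, the integral is also
$O(T^{-K'})$. Now use \eqref{differenced}.

If $|\beta|=1/T$, we use (a) with $\Lambda=T$ and with $2^dK$ in place of $K$.
In $Z(\Gamma;T,T)$ the factor $e^{-\pi|\xi(y)|^2}$ is an average of phases of
degree less than $d$. The other Gaussian is an absolutely summable combination
of translates of $1$-smooth functions of $h/T^2$. Lemma \ref{L:Weyl}, applied
to $\widetilde\bff$ with $X=T^2$ and $M=1$, gives
$Z(\Gamma;T,T)\ll T^{da-K'}$. This completes the proof of (b).

\smallskip
\noindent\textbf{Proof of (c).}
For $Y\ge T$, let $\mathfrak E(Y)$ be the set of $\alpha\in\mathfrak U$ with
$|S(\alpha)|\ge c_0Y^{-12Adt}$, where $c_0$ is a large constant. By (b) with
$Y$ in place of $T$, the part of $\mathfrak E(Y)$ in a cube of diameter $1/Y$
has diameter at most $(Y^{4A}/X)^d$. Hence $\mathfrak E(Y)$ has measure
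$O(Y^{5Adt}X^{-dt})$. We use $S\ll1$ on $\mathfrak E(T)$, and sum over the sets
$\mathfrak E(2Y)\setminus\mathfrak E(Y)$ with $Y=2^jT$. \qed

\subsection{Proof of Lemmas \ref{L:shrink} and \ref{L:centre}}\label{sec:Z}

Fix a direction $i$, and let $h'$ denote the tuple of the $h_j$ with $j\ne i$.
We can write $\Gamma(h)=v\cdot h_i$ and $\xi^{(i)}(y)=\sM y_i$, where the
vector $v$ and the $a\times n$ matrix $\sM$ depend on $h'$. Put
\[
 \|u\|_*^2=T_i^2\,u^\top\bigl(L_i^{-2}I_n+\sM^\top\sM\bigr)^{-1}u,\qquad
 \Theta(v)=\sum_{m\in\Z^n}e^{-\pi\|v-m\|_*^2}.
\]
Poisson summation in $h_i$ gives
\begin{equation}\label{Poisson}
 Z(\Gamma;\bL,\bT)=\sum_{h'}c(h')
 \det\bigl(L_i^{-2}I_a+\sM\sM^\top\bigr)^{-1/2}\,\Theta(v),
\end{equation}
where $c(h')>0$ does not depend on $\Gamma$, $L_i$ or $T_i$. We have
$0\le\Theta(v)\le\Theta(0)$, and $\Theta(v)$ is non-increasing in $L_i$.

\begin{proof}[Proof of Lemma \ref{L:shrink}]
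Positivity is clear from \eqref{Poisson}. Suppose that all $L_j$ lie in
$[\Lambda,\Lambda^2]$. Call $h'$ \emph{regular} if
$|\sM^\top\gamma|\ge\Lambda^{-1/2}|\gamma|$ for all $\gamma\in\R^a$. We claim
that the irregular $h'$ contribute $O(\Lambda^{-K})$ to $Z(0;\bL,\bT)$.

The points $u_j=y_j/L_j$ run over lattices of mesh at most $\Lambda^{-1/2}$.
Apart from a factor of at most $\Lambda^{2da}$, the contribution is bounded by
a Gaussian Riemann sum in these points. The terms with $|u'|>\log\Lambda$ are
negligible. Dividing the vectors $y_j$ by numbers greater than $1$ multiplies
the rows of $\sM$ by numbers at most $1$, and so does not increase its least
singular value. We may therefore rescale $u'$ by $2\log\Lambda$ and thicken
each lattice point to its cell. It then suffices to show that the points $u'$
of a fixed ball at which $\sM(u')$ has least singular value at most $\eps$ have
volume $O(\eps^{K'})$.

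By an $\eps$-net on the unit sphere of $\R^a$, it is enough to do this for the
set where $|\sM(u')^\top\gamma|\ll\eps$, uniformly in the unit vector $\gamma$.
Take $w_0\in C_c^\infty(\R^n)$ with $\widehat w_0\ge0$ everywhere and
$\widehat w_0\ge1$ on a large ball. Take a smooth compactly supported majorant
$w'\ge0$ of the ball in $u'$. The volume in question is at most
\[
 \int w'(u')\,\widehat w_0\bigl(\sM(u')^\top\gamma/\eps\bigr)\,\dx u'
 =\int w_0(u_i)w'(u')\,e\bigl(-\gamma\cdot\xi^{(i)}(u)/\eps\bigr)\,\dx u
 \ll\eps^{K'}
\]
by Lemma \ref{L:osc}. This proves the claim.

For regular $h'$, the determinant in \eqref{Poisson} equals
$(1+O(\Lambda^{-1}))\det(\sM\sM^\top)$. So, by the monotonicity of $\Theta$,
the inequality of the lemma holds when a single $L_i$ is lowered within
$[\Lambda,\Lambda^2]$. Lowering the parameters in turn proves it for
$L\le\Lambda^2$. The general case follows by iteration along
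$\Lambda,\Lambda^2,\Lambda^4,\dots$, since the errors are summable. The
inequality shows that $\limsup_LZ$ is finite and at most $\liminf_LZ$. For the
last assertion, compare the mixed parameters with $(2L,\dots,2L)$ and with
$(L,\dots,L)$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{L:centre}]
Fix $h'$. Completing the square, we write the part of the weight involving
$h_i$ as a translate of the centred Gaussian, times a constant at most $1$. By
Poisson summation, translating the Gaussian only multiplies the positive terms
of $\Theta$ by numbers of modulus $1$. Hence the modulus of the whole sum does
not decrease if we put $z_i=0$ and delete the added forms that do not involve
$h_i$. After doing so for $i=1,\dots,d$ we are left with \eqref{Z-def}.
\end{proof}

\subsection{Proof of Theorem \ref{Th:inverse}}

Let $\mathcal A$ be the space of real polynomials in variables indexed by $\J$
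that is spanned by the monomials whose sets $I$ partition $\{1,\dots,d\}$. If
$\Psi\in\mathcal A$, then $\Psi(\xi(h))$ is a $d$-linear form.

An \emph{$m$-array} assigns a real number to each $(j,I)\in\J$ and each element
of $\{1,\dots,m\}^I$. It thus attaches to every
$\mathbf r\in\{1,\dots,m\}^d$ a vector $\xi(\mathbf r)\in\R^{\J}$, with
subvectors $\xi^{(i)}(\mathbf r)$. Call a function
$f\colon\{1,\dots,m\}^d\to\R$ \emph{compatible} with the array if, for each
$i$, we have $f(\mathbf r)=\gamma_i(\mathbf r)\cdot\xi^{(i)}(\mathbf r)$ with
$\gamma_i(\mathbf r)$ independent of $r_i$. We use the following lemma, which
is proved at the end of this subsection.

\begin{Lemma}\label{L:array}
Let $m$ be large in terms of $d$ and $s$. For all $m$-arrays outside a proper
algebraic subset, every compatible function equals $\Psi(\xi(\mathbf r))$ for a
unique $\Psi\in\mathcal A$.
\end{Lemma}

To avoid a hierarchy of small parameters, we work in a countably saturated
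non-standard model and fix an unlimited $L$. All other parameters are standard,
and $\approx$ denotes equality up to an infinitesimal. Let $\mu_{\bT}$ be the
Loeb measure \cite{Loeb} on tuples $h$ given by the terms of $Z(0;L,\bT)$.

A \emph{pattern} consists of a finite set of vertices and a set of constraints
$(j,I)$, where $I$ is a set of $k_j$ vertices. Attaching a vector variable to
each vertex, we obtain a derived system of forms $\widetilde g_j(h_I)$. This
system satisfies (I). Indeed, in a forbidden relation choose a top-degree term
$\widetilde g_j(h_I)$ with non-zero coefficient. Setting the vectors in $I$
equal to $x$ and the others to $0$ gives a forbidden relation for $\bg$. Thus
\eqref{asymp} and \eqref{upper} hold for all patterns whose size is bounded in
terms of $d$ and $s$.

In particular they hold for $\xi$. By \eqref{upper}, $\mu_{\bT}$ is carried by
the $h$ for which $h/L$ and $\xi(h)$ are limited. By \eqref{asymp}, the law of
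$\xi(y)$ can be computed by integrating over $h$ instead of summing, and a
change of variables then removes $\bT$. So the total mass $Z_0$ of $\mu_{\bT}$,
and the law of $\xi(y)$, do not depend on $\bT$. Our hypothesis implies that
$Z_0>0$.

\smallskip
\noindent\textbf{The fibres.}
Fix a direction $i$. Let $\mu'$ be the measure on tuples $h'$ for which
\eqref{Poisson} reads $Z=\int\Theta(v)\,\dx\mu'$. It does not depend on $T_i$.
Halving $T_i$ at least doubles $\Theta(0)-1$. This follows by grouping the
non-zero $m$ into rays, since
\[
 \sum_{j\ge1}e^{-\pi j^2z^2/4}\ge2\sum_{j\ge1}e^{-\pi j^2z^2}.
\]
The total mass is unchanged, so $\int(\Theta(0)-1)\,\dx\mu'\approx0$. Hence
$\mu'$ is the marginal of $\mu_{\bT}$. Also, for almost every $h'$, all
non-zero $m$ have unlimited norm $\|m\|_*$.

For such $h'$, let $\rho(v)\in[0,\infty]$ be the standard part of
$\min_m\|v-m\|_*$. Then $\Theta(v)\approx e^{-\pi\rho(v)^2}$, and
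\begin{equation}\label{Zrho}
 Z_\infty(\Gamma;\bT)=\int e^{-\pi\rho(v)^2}\,\dx\mu'.
\end{equation}
The standard integers $j$ with $\rho(jv)<\infty$ form a group $q\Z$, and
$\rho(jqv)=|j|\rho(qv)$. The conditional mean of $e(j\Gamma)$ given $h'$ is
$\Theta(jv)/\Theta(0)\approx e^{-\pi\rho(jv)^2}$. Write $\|\cdot\|$ for the
distance to the nearest integer. By Fej\'er's kernel,
\[
 \Pr\bigl(\|\Gamma\|\le\eps\mid h'\bigr)
 \ll\eps\sum_{|j|\le1/\eps}e^{-\pi\rho(jv)^2}
 \ll\eps+\min\Bigl(\frac1q,\frac{\eps}{\rho(qv)}\Bigr),
\]
where the last term is absent if $q=0$. So, when $\eps/\delta$ is small enough,
\begin{equation}\label{conc}
 \Pr\bigl(\|\Gamma\|\le\eps\mid h'\bigr)\ge\delta
 \quad\Longrightarrow\quad
 1\le q\ll1/\delta,\qquad\rho(qv)\ll\eps/\delta,
\end{equation}
with absolute implied constants.

Suppose now that $\rho(v)<\infty$, and let $m$ be the nearest integer vector.
By the claim in the proof of Lemma \ref{L:shrink}, almost every $h'$ is regular
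with $\Lambda=L$. Write $v-m=u+\sM^\top\gamma/T_i$ with $\sM u=0$. Then
\[
 \|v-m\|_*^2\approx(T_iL|u|)^2+|\gamma|^2.
\]
Doubling $L_i$ multiplies the first term by $4$, and changes the second term
and the weights of $\mu'$ only by factors $\approx1$. By Lemma \ref{L:shrink}
it does not change \eqref{Zrho}. Therefore $Lu\approx0$ almost everywhere on
$\{\rho(v)<\infty\}$. Almost everywhere on this set, we thus have
\begin{equation}\label{linear}
 \Gamma(h)\approx\gamma(h')\cdot\xi^{(i)}(y)\pmod1,\qquad
 |\gamma(h')|\approx\rho(v).
\end{equation}
All of this holds for every standard $d$-linear form, every direction and
every $\bT$.

\smallskip
\noindent\textbf{A common real lift.}
By \eqref{Zrho} in direction $1$, there are $c,c_1>0$ such that
$\mu'\{\rho(v)\le c_1\}\ge4c$. Choose $c_2$ such that
$\mu_{\bT}\{|\xi(y)|>c_2\}\le c$ for all $\bT$. Let $\eps>0$ be small, and
multiply $T_1$ by $\eps/(2c_1c_2)$. This multiplies $\rho$ by the same factor
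and leaves $\mu'$ unchanged. By \eqref{linear}, for the new $\bT$,
\[
 \mu_{\bT}\bigl\{\|\Gamma\|\le\eps,\ |\xi(y)|\le c_2\bigr\}\ge3c .
\]
From this set remove every $h$ which, in some direction, lies in a fibre with
$\Pr(\|\Gamma\|\le\eps\mid h')<c/(dZ_0)$. Measure at least $2c$ remains.

By \eqref{conc}, there is a positive integer $Q$, independent of $\eps$, such
that on the remaining set $\rho(Qv)\ll\eps$ in every direction. The implied
constant is also independent of $\eps$. Apply \eqref{linear} to $Q\Gamma$. If
$\eps$ is small enough, the $d$ right-hand sides have modulus less than $1/4$.
They agree modulo $1$, so they agree as real numbers, up to infinitesimals.

The coordinates of $\xi(y)$ and $\xi(h)$ differ by standard factors. By inner
regularity, there is therefore an internal set $\mathcal G$ of positive measure
on which
\begin{equation}\label{lift}
 Q\Gamma(h)\approx f(h)\pmod1,\qquad
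 f(h)\approx\gamma_i\cdot\xi^{(i)}(h)\quad(1\le i\le d).
\end{equation}
Here $f(h)$ is a standard real number, and $\gamma_i$ is a standard vector
depending only on the $h_j$ with $j\ne i$. We may assume that $|h|\le UL$ and
$|\xi(h)|\le U$ on $\mathcal G$, for some standard $U$.

\smallskip
\noindent\textbf{Construction of the polynomial.}
A \emph{realization} of a pattern assigns to each vertex an integer vector of
length at most $UL$, so that $|\widetilde g_j(h_I)|\le U$ for all constraints.
By \eqref{upper} there are $O(V)$ realizations, where $V$ is the product of a
factor $L^n$ for each vertex and a factor $L^{-k_j}$ for each constraint. Call
an internal set of realizations \emph{large} if it has $\gg V$ elements. Thus
$\mathcal G$ is large.

A subset of the vertices, with the constraints contained in it, is a
sub-pattern; let $V'$ be the corresponding number. Gluing $p$ copies of the
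pattern along the sub-pattern gives a pattern whose number is $V^p/V'^{\,p-1}$.
If $\mathcal H$ is large, then:
\begin{itemize}
\item[(i)] the $p$-tuples of elements of $\mathcal H$ that agree on the
sub-pattern form a large set;
\item[(ii)] the restrictions of the elements of $\mathcal H$ to the sub-pattern
form a large set.
\end{itemize}
Here (i) follows from H\"older's inequality and the upper bound for the
sub-pattern. Likewise (ii) follows from Cauchy's inequality and the upper bound
for two glued copies.

Let $m$ be as in Lemma \ref{L:array}. Apply (i) to $\mathcal G$ with $p=2m$, in
each of the $d$ directions in turn. We obtain a large set of families
$H=(h_i^{(r)})_{i\le d,\,r\le2m}$ all of whose transversals
$(h_1^{(r_1)},\dots,h_d^{(r_d)})$ lie in $\mathcal G$. Write $H=(H_1,H_2)$,
according as $r\le m$ or $r>m$. The standard parts of the values of the
constraints form a $2m$-array for $H$, and $m$-arrays for $H_1$ and $H_2$.

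By \eqref{asymp}, the law of these arrays is absolutely continuous. So there is
a large subset $\mathcal H$ on which all three avoid the exceptional sets of
Lemma \ref{L:array}. By \eqref{lift}, the values of $f$ on the transversals
form a compatible function. Hence each $H\in\mathcal H$ determines
$\Psi_H\in\mathcal A$ with $f\approx\Psi_H(\xi)$ on its transversals. By
uniqueness, $\Psi_H$ is determined by $H_1$ alone, and also by $H_2$ alone.

By (i), the triples $(H_1,H_2,H_1')$ with $(H_1,H_2)$ and $(H_1',H_2)$ in
$\mathcal H$ form a large set. In each of them, $H_1$ and $H_1'$ determine the
same polynomial. Apply (ii) to the sub-pattern made of $H_1$ and of the first
transversal $h$ of $H_1'$. No constraint links $H_1$ with $h$. So a single
$H_1$ occurs together with a large set of $h$. Let $\Psi$ be its polynomial and
put $\Gamma_1=Q\Gamma-\Psi(\xi)$. Then
\begin{equation}\label{atom}
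 \mu_{\bT}\{\|\Gamma_1\|\approx0\}=c_3>0 .
\end{equation}

\smallskip
\noindent\textbf{Removal of the constraints.}
In direction $1$, the fibres on which the event in \eqref{atom} has conditional
probability at least $c_3/(2Z_0)$ have $\mu'$-measure at least $c_3/2$. Let
$\eps\to0$ in \eqref{conc}. We find a positive integer $Q_1$, depending only on
$c_3$ and $Z_0$, such that $\rho=0$ for the form $Q_1\Gamma_1$ on these fibres.
This property does not depend on $T_1$. By \eqref{linear}, we have
$\mu_{\bT}\{\|Q_1\Gamma_1\|\approx0\}\ge c_3/2$ for every value of $T_1$.

Repeat this argument in the other directions, and use \eqref{Zrho} at the last
step. We obtain a positive integer multiple $\Gamma_2$ of $\Gamma_1$ such that
$Z_\infty(\Gamma_2;T)\ge2^{-d}c_3$ for all $T\ge1$. By Lemma \ref{L:shrink},
there is a fixed $\Lambda$ such that
\[
 Z(\Gamma_2;\Lambda,T)\ge2^{-d-1}c_3\qquad\text{for all }T\ge1 .
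\]
The left-hand side is $T^{-nd}\sum_hW(h/T)e(\Gamma_2(h))$ for a fixed Schwartz
function $W$. If $\Gamma_2$ had an irrational coefficient, this would tend to
$0$ as $T\to\infty$, by Weyl's equidistribution theorem for polynomials in
several variables. So $\Gamma_2$ is rational, and hence so is
$\Gamma-\Psi(\xi)/Q$. \qed

\begin{proof}[Proof of Lemma \ref{L:array}]
We first find a $\{0,1\}$-valued array with the following property. Given $i$,
$\mathbf r$, $\mathbf r'$ and $z\in\{0,1\}^{\J_i}$, one can replace $r_i$ and
$r_i'$ by a common index so that $\xi^{(i)}=z$ at both of the new tuples. In a
random array each index works with probability at least $4^{-a}$, independently
of the others. So such an array exists as soon as
$d\,m^{2d}2^a(1-4^{-a})^m<1$.

In this array $\xi(\mathbf r)$ takes every value in $\{0,1\}^{\J}$, as one sees
by changing $r_1,\dots,r_d$ in turn. Let $f$ be compatible, and suppose that
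$\xi(\mathbf r)=\xi(\mathbf r')$. Replacing $r_i$ and $r_i'$ by a suitable
common index for $i=1,\dots,d$, we make the two tuples equal without changing
$\xi$ or $f$. Hence $f=\Psi(\xi)$ for a function $\Psi$ on $\{0,1\}^{\J}$,
which we identify with its multi-affine interpolant. Varying $r_i$ alone shows
that $\Psi$ is a linear form in the variables of $\J_i$ when the others are
fixed. So every monomial of $\Psi$ contains exactly one variable from each
$\J_i$, that is, $\Psi\in\mathcal A$.

Now consider the real arrays for which $\Psi\mapsto\Psi(\xi)$ is injective on
$\mathcal A$, and for which the vectors $\xi^{(i)}(\mathbf r)$ span $\R^a$
whenever $r_i$ alone varies. They form a Zariski open set containing our
example. On this set, compatibility is the vanishing of certain minors of order
$a+1$. These are linear equations in $f$ whose coefficients are polynomials in
the entries of the array. Their solution space has dimension $\dim\mathcal A$
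at the example, hence dimension at most $\dim\mathcal A$ on a non-empty Zariski
open subset. It always contains the functions $\Psi(\xi)$, and the lemma
follows.
\end{proof}

\subsection{Auxiliary lemmas}

It remains to prove the consequences of large rank used above. They do not
depend on the preceding results.

\begin{Lemma}\label{L:derived}
A system derived from $\bF$ has rank at least $\rk\bF$.
\end{Lemma}

\begin{proof}
In degree $1$ this is linear independence. A non-zero combination of degree
$k\ge2$ has the shape $H=\sum_{\mathbf a}(G^{\mathbf a})_{\mathbf a}$, where
each $G^{\mathbf a}$ is a combination of the $F_i$ of degree $k$. Choose
integers $b_1,\dots,b_m$ such that $\mathbf b\cdot\mathbf a$ has a unique
minimum, at $\mathbf a_0$ say, among the $\mathbf a$ with $G^{\mathbf a}\ne0$.
Then
\[
 z^{-\mathbf b\cdot\mathbf a_0}H(z^{b_1}u_1,\dots,z^{b_m}u_m)
 \longrightarrow(G^{\mathbf a_0})_{\mathbf a_0}\qquad(z\to0).
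\]
The singular loci are cones, so their dimension is upper semicontinuous. Hence
$H$ has rank at least that of the limit. Restriction to a linear subspace does
not increase the rank. On the diagonal $u_1=\dots=u_m$, the limit is a non-zero
multiple of $G^{\mathbf a_0}$.
\end{proof}

\begin{Lemma}\label{L:sublevel}
Let $\bff$ be a system of $t$ real forms of degree $k\ge2$ and rank $r\ge1$.
Uniformly for unit vectors $\theta\in\R^t$ and $0<\eps\le1$, the points
$u=(u_1,\dots,u_{k-1})$ of a fixed ball with
$|\theta\cdot\widetilde\bff(\cdot,u)|\le\eps$ have volume
$O(\eps^{r/(k-1)-t-1})$.
\end{Lemma}

\begin{proof}
The complex $\theta$ for which $\theta\cdot\bff$ has rank at least $r$ form a
Zariski open set $\mathcal O$, which is defined over $\R$ and contains
$\R^t\setminus\{0\}$. Let $Y$ be the subscheme of
$\mathcal X=\mathcal O\times\C^{n(k-1)}$ cut out by the $n$ equations
$\theta\cdot\widetilde\bff(\cdot,u)=0$. By a theorem of Musta\c t\u a
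\cite[Corollary 0.2]{Mustata}, its log canonical threshold is
\[
 \dim\mathcal X-\sup_{m\ge1}\frac{\dim Y_{m-1}}m,
\]
where $Y_{m-1}$ is the scheme of points of $Y$ over $\C[z]/(z^m)$.

For a jet $\theta(z)$, the jets $u(z)$ satisfying the equations form a cone.
For $c\ne0$ this cone is isomorphic to the one for $\theta(cz)$. Letting
$c\to0$, we see that its dimension is at most that of the cone $\mathcal C$ for
the constant jet $\theta(0)$. Put $G=\theta(0)\cdot\bff$ and
$p=\lceil m/(k-1)\rceil$. Consider the linear space on which all the $u_i$
equal one polynomial $y(z)$ of degree less than $p$. Since $(k-1)(p-1)<m$, the
equations of $\mathcal C$ on this space say that $\nabla G(y(z))$ vanishes
identically. Evaluating at $p$ distinct points, we see that they define a
subset of codimension at least $pr$. As $\mathcal C$ is a cone, it too has
codimension at least $pr\ge mr/(k-1)$. So the threshold is at least $r/(k-1)$.

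Take a log resolution defined over $\R$. Let $a_i$ be the multiplicities of the
inverse image of $Y$, and $b_i$ those of the Jacobian. The threshold is
$\min(b_i+1)/a_i$. In real charts,
$|\theta\cdot\widetilde\bff(\cdot,u)|^{-c}\,\dx\theta\,\dx u$ is comparable to
$\prod|y_i|^{b_i-ca_i}\,\dx y$. It is therefore locally integrable on
$\mathcal X(\R)$ for $c<r/(k-1)$. Hence the joint sublevel set in $(\theta,u)$,
with $1/2\le|\theta|\le2$, has volume $O(\eps^{r/(k-1)-1})$. Moving $\theta$ by
at most $\eps/2$ changes the expression by $O(\eps)$. So passing to a single
$\theta$ loses a factor $O(\eps^{-t})$.
\end{proof}

\begin{Lemma}\label{L:osc}
Let $K\ge1$, and let $w$ be $M$-smooth. Then
\begin{equation}\label{osc}
 \int w(u)\,e\bigl(\gamma\cdot\bF(u)\bigr)\,\dx u\ll|\gamma|^{-K}
 \qquad\text{for }|\gamma|\ge M^4 .
\end{equation}
Moreover, $\sigma_w\ll1$, and $\sigma_w$ has Lipschitz constant $O(M^{4R+4})$.
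For $P\ge M^4$ we have
\[
 \int_{\gamma\in\R^t,\ |\gamma|\le P}
 \sigma^{\bg}_{w_\gamma}(\zeta')\,e(-\gamma\cdot\zeta_0)\,\dx\gamma
 =\sigma_w(\zeta)+O(P^{-1}).
\]
\end{Lemma}

\begin{proof}
Put $\theta=\gamma/|\gamma|$ and $\eps=|\gamma|^{-1/4}$. Let $\mathfrak E$ be
the part of the support of $w$ where $|\nabla(\theta\cdot\bF)|\le2\eps$. Write
$\theta_k$ and $\bF_k$ for the components of degree $k$, and choose $k$
maximizing $|\theta_k|\eps^{-k/(2d)}$. Then $|\theta_k|\gg\eps^{1/2}$, and
$|\theta_l|\le\eps^{1/(2d)}|\theta_k|$ for $l>k$. If all vertices of a cube with
edges $h_1,\dots,h_{k-1}$ lie in $\mathfrak E$, differencing the gradient gives
\[
 \bigl|\theta_k\cdot\widetilde\bF_k(\cdot,h_1,\dots,h_{k-1})\bigr|
 \ll\eps^{1/(2d)}|\theta_k| .
\]
For $k=1$ this shows that $\mathfrak E$ is empty when $\eps$ is small. For
$k\ge2$, Cauchy's inequality shows that such cubes have measure
$\gg\operatorname{vol}(\mathfrak E)^{2^{k-1}}$. Lemma \ref{L:sublevel} then
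gives $\operatorname{vol}(\mathfrak E)\ll\eps^{4K}$.

Now split $w$ by a smooth cut-off in $\nabla(\theta\cdot\bF)/\eps$. One part is
supported in $\mathfrak E$. The other is $\eps^{-1}$-smooth and is supported
where the gradient has length at least $\eps$. There each integration by parts
saves a factor $|\gamma|\eps^2=|\gamma|^{1/2}$. This proves \eqref{osc}.

The existence of $\sigma_w$, the Lipschitz bound and the last formula follow
from \eqref{osc} by Fourier inversion. The bound $\sigma_w\ll1$ follows by
majorizing $|w|$ by a $1$-smooth function.
\end{proof}

\begin{Lemma}\label{L:Weyl}
Let $K,T\ge1$, let $\bff$ be a system of forms of degree $d$, and let $w$ be
$M$-smooth. If $(MT/X)^d\le|\beta|\le1/T$, then, uniformly over real
polynomials $p$ of degree less than $d$,
\[
 X^{-n}\sum_{x\in\Z^n}w(x/X)\,e\bigl(\beta\cdot\bff(x)+p(x)\bigr)\ll T^{-K}.
\]
\end{Lemma}

\begin{proof}
We may assume that $T$ is large, and we note that $X\ge MT$. By Poisson
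summation, such an average with a linear phase $v\cdot x$ is $O(T^{-K'})$
whenever $MT^{1/2}/X\le|v|\le1/2$. This settles the case $d=1$.

For $d\ge2$, put $B=\min(X,c|\beta|^{-1/(d-1)})$ with $c>0$ small. Then
$B\gg T^{1/d}$ and $X|\beta|B^{d-1}\gg MT$. Apply van der Corput's inequality
$d-1$ times, with shifts $|h_i|\le B$. The $2^{d-1}$-th power of our average is
bounded by the mean over $h$ of the moduli of averages with $M$-smooth weights
and linear phases $v=\beta\cdot\widetilde\bff(\cdot,h)$. Here $|v|\le1/2$ by
the choice of $c$. These averages are negligible unless
\[
 \bigl|\theta\cdot\widetilde\bff(\cdot,h/B)\bigr|\ll T^{-1/2},
 \qquad\theta=\beta/|\beta| .
\]
Thicken each such point $h/B$ to a cube of side $1/B$, and apply Lemma
\ref{L:sublevel} with $\eps\asymp T^{-1/d}$. It shows that the proportion of
such $h$ is $O(T^{-K'})$, which completes the proof.
\end{proof}

\begin{thebibliography}{99}

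\bibitem{BG}
V.~Bentkus and F.~G\"otze, \emph{Lattice point problems and distribution of
values of quadratic forms}, Ann. of Math. \textbf{150} (1999), 977--1027.

\bibitem{Birch}
B.~J. Birch, \emph{Forms in many variables}, Proc. Roy. Soc. London Ser. A
\textbf{265} (1962), 245--263.

\bibitem{BHB}
T.~D. Browning and D.~R. Heath-Brown, \emph{Forms in many variables and
differing degrees}, J. Eur. Math. Soc. \textbf{19} (2017), 357--394.

\bibitem{Chow}
S.~Chow, \emph{Equidistribution of values of linear forms on a cubic
hypersurface}, Algebra Number Theory \textbf{10} (2016), 421--450.

\bibitem{DM}
S.~G. Dani and G.~A. Margulis, \emph{Orbit closures of generic unipotent flows
on homogeneous spaces of $\mathrm{SL}(3,\R)$}, Math. Ann. \textbf{286} (1990),
101--128.

\bibitem{Davenport}
H.~Davenport, \emph{Analytic methods for Diophantine equations and Diophantine
inequalities}, second ed., Cambridge U.P., 2005.

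\bibitem{DH}
H.~Davenport and H.~Heilbronn, \emph{On indefinite quadratic forms in five
variables}, J. London Math. Soc. \textbf{21} (1946), 185--193.

\bibitem{Freeman}
D.~E. Freeman, \emph{Asymptotic lower bounds and formulas for Diophantine
inequalities}, Number theory for the millennium, II, A K Peters, 2002,
pp.~57--74.

\bibitem{Gorodnik}
A.~Gorodnik, \emph{Oppenheim conjecture for pairs consisting of a linear form
and a quadratic form}, Trans. Amer. Math. Soc. \textbf{356} (2004), 4447--4463.

\bibitem{KZ}
D.~Kazhdan and T.~Ziegler, \emph{Properties of high rank subvarieties of affine
spaces}, Geom. Funct. Anal. \textbf{30} (2020), 1063--1096.

\bibitem{LZ}
A.~Lampert and T.~Ziegler, \emph{Relative rank and regularization}, Forum Math.
Sigma \textbf{12} (2024).

\bibitem{Loeb}
P.~A. Loeb, \emph{Conversion from nonstandard to standard measure spaces and
applications in probability theory}, Trans. Amer. Math. Soc. \textbf{211}
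(1975), 113--122.

\bibitem{Lovett}
S.~Lovett, \emph{The analytic rank of tensors and its applications}, Discrete
Anal. (2019), Paper No.~7.

\bibitem{Margulis}
G.~A. Margulis, \emph{Discrete subgroups and ergodic theory}, Number theory,
trace formulas and discrete groups (Oslo, 1987), Academic Press, 1989,
pp.~377--398.

\bibitem{Muller}
W.~M\"uller, \emph{Systems of quadratic Diophantine inequalities and the value
distribution of quadratic forms}, Monatsh. Math. \textbf{153} (2008), 233--250.

\bibitem{Mustata}
M.~Musta\c t\u a, \emph{Singularities of pairs via jet schemes}, J. Amer. Math.
Soc. \textbf{15} (2002), 599--615.

\bibitem{Parsell}
S.~T. Parsell, \emph{On simultaneous diagonal inequalities}, J. London Math.
Soc. \textbf{60} (1999), 659--676; \emph{III}, Q. J. Math. \textbf{53} (2002),
347--363.

\bibitem{RM}
S.~L. Rydin Myerson, \emph{Quadratic forms and systems of forms in many
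variables}, Invent. Math. \textbf{213} (2018), 205--235.

\bibitem{SchmidtOdd}
W.~M. Schmidt, \emph{Diophantine inequalities for forms of odd degree}, Adv.
Math. \textbf{38} (1980), 128--151.

\bibitem{Schmidt}
W.~M. Schmidt, \emph{The density of integer points on homogeneous varieties},
Acta Math. \textbf{154} (1985), 243--296.

\end{thebibliography}
\end{document}
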